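\documentclass{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up of the $s$-Schr\"odinger maps]{Finite time blow-up of the $s$-Schr\"odinger maps below the half-wave exponent}
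\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth solutions of
\[
\begin{cases}
\partial_t u=-u\wedge(-\Delta)^s u\\
u:\R^n\times[0,T)\to\S^2
\end{cases}
\]
can become discontinuous in finite time, already on the line. This holds for all $s<1/2$ close to $1/2$ and all $n\ge1$, for data that are constant outside a compact set and have arbitrarily small energy. The singularity is described by an analytic self-similar profile which bifurcates from a half-harmonic map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the breakdown of smooth solutions $u:\R^n\times[0,T)\to\S^2$ of
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t u=-u\wedge(-\Delta)^s u\\
u(\cdot,0)=u_0,
\end{cases}
\end{equation}
where $\wedge$ is the vector product. Solutions that tend to $Q=(0,0,1)$ at infinity conserve the energy $\frac12\|u\|_{\dot H^s}^2$ and the mass $\frac12\|u-Q\|_{L^2}^2=\int(1-u_3)$. The scale invariant Sobolev space is $\dot H^{n/2}$. On the line the problem is therefore energy critical for $s=1/2$ and supercritical for $s<1/2$.

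For $s=1$, \eqref{eq:main} describes Schr\"odinger maps. Smooth solutions are global if $n=1$ \cite{CSU}, or if $n\ge2$ and the critical norm is small \cite{BIKT}. Large solutions in the plane can blow up \cite{MRR,Perelman,JXYZ}. Self-similar solutions are studied in \cite{GSZ}.

For $s=1/2$ one obtains half-wave maps \cite{KS,LS}, with small data theories for $n\ge3$ in \cite{KS,KK,Marsden,RS}. On the line this equation is integrable. G\'erard and Lenzmann proved that rational data of any size have global smooth solutions \cite{GL1}. The flow is globally well-posed in the critical space $H^{1/2}$, both on the circle \cite{GL2} and on the line \cite{TT}.

We show that the picture changes as soon as $s$ drops below $1/2$: a smooth solution can leave the critical space in finite time.

\begin{theorem}\label{th:main}
There is $s_0<1/2$ such that the following holds for all $s\in(s_0,1/2)$ and $n\ge1$. There are $T<\infty$ and a smooth $u_0:\R^n\to\S^2$, equal to $Q$ outside a compact set, such that the solution of \eqref{eq:main} is smooth on $[0,T)$ and has these properties.
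\begin{enumerate}
\item As $t\to T$,
\[
\|\nabla u(t)\|_{L^\infty}\approx (T-t)^{-\frac1{2s}},\qquad \|u(t)\|_{\dot H^{n/2}}\to\infty .
\]
\item With $U,b,\nu,A$ from Theorem \ref{th:profile} and $\lambda=(2sb(T-t))^{\frac1{2s}}$,
\[
\big|u(x,t)-R_{\nu\log\lambda}\,U(\varrho(x)/\lambda)\big|\lesssim(|\varrho(x)|+\lambda)^{1/5}.
\]
\item Away from $\{\varrho=0\}$ the solution extends smoothly to $t=T$, and
\[
u(\cdot,T)=\big(A\sgn(\varrho)|\varrho|^{i\nu},\sqrt{1-|A|^2}\big)+O(|\varrho|^{1/5}).
\]
In particular $u(\cdot,T)$ is discontinuous at every point of $\{\varrho=0\}$.
\end{enumerate}
\end{theorem}

In this statement $\varrho(x)=x$ if $n=1$ and $\varrho(x)=|x|-1$ if $n\ge2$, so the singular set is a point or a sphere. We identify $\R^3$ with $\C\times\R$ and write $R_\gamma(z,x_3)=(e^{i\gamma}z,x_3)$. Since $n>2s$, rescaling makes the support of $u_0-Q$, the mass and the energy as small as we wish.

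The profile $U$ is a perturbation of the half-harmonic map
\[
W(y)=\Big(\frac{2y}{1+y^2},\,0,\,\frac{y^2-1}{1+y^2}\Big),
\]
which is a stationary solution for $n=1$, $s=1/2$.

\begin{theorem}\label{th:profile}
Let $\eps=1-2s>0$ be small. There are numbers
\[
\omega=\tfrac12\eps\,(1+o(1)),\qquad b=\tfrac\pi2\eps^2(1+o(1))\qquad(\eps\to0)
\]
and a real analytic $U:\R\to\S^2$ with $U(0)=-Q$ and $\|U-W\|_{L^\infty}\lesssim\eps\log(1/\eps)$ such that
\begin{equation}\label{eq:profile}
b\,yU'+U\wedge\big((-\Delta)^sU+\omega Q\big)=0 .
\end{equation}
For all $j\ge0$,
\begin{equation}\label{eq:symbol}
|U^{(j)}(y)|\lesssim_{j,s}\la y\ra^{-j},\qquad |(-\Delta)^sU^{(j)}(y)|\lesssim_{j,s}\la y\ra^{-j-2s}.
\end{equation}
With $\nu=\omega/b$ and some $A\in\C\setminus\{0\}$, we have $U_1+iU_2=A\sgn(y)|y|^{i\nu}+O_s(|y|^{-2s})$ as $|y|\to\infty$.
\end{theorem}

Equation \eqref{eq:profile} says that $R_{\nu\log\lambda}U(x/\lambda)$ is an exact solution of \eqref{eq:main} on the line.

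The study of \eqref{eq:main} for other fractional exponents was proposed in \cite{model}. For $s\in(1/2,1)$, local well-posedness for small subcritical data was proved in \cite{D}. Dughayshim and Schikorra \cite{DS} then obtained global solutions for $n\ge5$ and data that are small in $\dot B^{n/2}_{2,1}$. These results leave open what large solutions do. We know of no published example of blow-up from smooth data for any $s<1$, and of none for $n=1$. Our argument is perturbative in $s$. It gives no explicit value of $s_0$, and it does not settle the range $0<s\le s_0$. We also do not determine whether the blow-up is stable.

The heuristics are as follows. The bubble $W(\cdot/\lambda)$ has mass $2\pi\lambda$ and energy close to $\pi\lambda^\eps$. At $\lambda=1$ it should thus precess about $Q$ with frequency $\omega\approx\eps/2$, the derivative of the energy with respect to the mass. This frequency lies in the continuous spectrum of $(-\Delta)^s$. The slowly decaying tail of $W$ then emits mass at the rate $4\pi^2\omega^2$, and the bubble shrinks with speed $b\approx2\pi\omega^2$. This is a form of radiation damping, cf.\ \cite{SW}.

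Self-similar blow-up near a critical exponent is known for the nonlinear Schr\"odinger equation \cite{MRS,BMR} and for generalized KdV \cite{Koch}. Like Koch, we use a Lyapunov--Schmidt reduction. In those problems the profile solves an ODE, whereas \eqref{eq:profile} is nonlocal and quasilinear, and the small term $b\,yU'$ is the one of highest order. Moreover the emitted wave has amplitude about $\eps$ and does not decay, while inverting the linear operator costs $b^{-1}\approx\eps^{-2}$. Size alone thus does not make the cubic terms perturbative. We work with functions holomorphic in a strip, and gain a power of $\eps$ from van der Corput's lemma. We also use that in stereographic coordinates the nonlinearity contains two differences, as computed in \cite[Appendix D]{DS}. The resulting bounds are too crude to find $b$ by projecting the equation, so we obtain $b$ from the local conservation of mass.

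To pass from Theorem \ref{th:profile} to Theorem \ref{th:main} we follow a known scheme, see \cite{MRRS,Li}. The linearized flow is a contraction up to a compact operator, and the finitely many remaining modes are fixed by a topological argument. The idea of placing a one-dimensional singularity on a sphere is due to Rapha\"el \cite{Raphael}.

\subsection*{Outline}
Section \ref{s:spaces} contains the function spaces and the linear theory. In Section \ref{s:reduction} we turn \eqref{eq:profile} into a scalar equation. We solve it up to a multiplier in Section \ref{s:I}. In Section \ref{s:II} we remove the multiplier and prove Theorem \ref{th:profile}. Section \ref{s:III} treats the evolution near $U$, and Section \ref{s:proof} completes the proof of Theorem \ref{th:main}. Two facts about $(-\Delta)^s$ and the local theory are in the appendices.

\section{Resolution spaces}\label{s:spaces}
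\subsection*{Notation}
We set $\alpha=2s=1-\eps$ with $0<\eps\le1/32$, $L=\log(1/\eps)$ and $\la y\ra=(1+|y|^2)^{1/2}$. On the line we write $\Lambda=(-\Delta)^s$, that is
\[
\Lambda f(y)=\int_\R(f(y)-f(y+h))K(h)\,dh,\qquad K(h)=\frac{c_\alpha}{|h|^{1+\alpha}},\quad c_\alpha=\frac{\Gamma(1+\alpha)}{\pi}\sin\frac{\pi\alpha}2 .
\]
We abbreviate $f_h=f(\cdot+h)$ and $\|f\|_p=\|f\|_{L^p}$. We fix an even $\chi\in C_c^\infty((-2,2),[0,1])$ with $\chi=1$ on $[-1,1]$, and put
\[
\phi(y)=\frac y{1+y^2},\qquad V(y)=\frac2{1+y^2}.
\]
Until the end of Section \ref{s:II}, $\eps$ is sufficiently small and
\begin{equation}\label{eq:box}
\eps/4\le\omega\le\eps,\qquad \eps^2/4\le b\le8\eps^2 .
\end{equation}
Unless stated otherwise, constants in these sections do not depend on $\eps,\omega,b$, and $o(\cdot)$ refers to $\eps\to0$, uniformly in \eqref{eq:box}. We often use that $\eps^\eps\to1$.

\subsection{The spaces}
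For $f$ holomorphic in the strip $\mathcal D=\{|\im y|<1/2\}$ let
\[
\|f\|_X=\|f\|_{C^{1/8}(\mathcal D)},\qquad \|f\|_Y=\sup_{|\sigma|<1/2}\|f(\cdot+i\sigma)\|_2,\qquad \|f\|_{Y_1}=\|f\|_Y+\|yf\|_Y,
\]
\[
[f]=\sup_{h\in\R\setminus\{0\}}|h|^{-15/16}\|f_h-f\|_Y .
\]
The norm of $X$ includes the supremum, so $X$ is a Banach algebra. The spaces $Y$ and $Y_1$ consist of the \emph{odd} functions with finite norm. A bound $|f|\le\la y\ra^{-7/4}$ on $\mathcal D$ implies $\|f\|_{Y_1}\lesssim1$. On $\mathcal D$, the symbol $\bar f$ means $\overline{f(\bar y)}$.

For odd $F$ we use the sine transform and the bilinear pairing
\[
F(y)=\int_0^\infty\hat F(\xi)\sin(y\xi)\,d\xi,\qquad \la F_1,F_2\ra=\int_\R F_1F_2=\pi\int_0^\infty\hat F_1\hat F_2 .
\]
Thus $\hat\phi=e^{-\xi}$ and $\widehat{V\phi}=\xi e^{-\xi}$. By the Paley--Wiener and Plancherel theorems,
\[
\|F\|_Y\approx\|e^{\xi/2}\hat F\|_2,\qquad \|F\|_{Y_1}\approx\|e^{\xi/2}\hat F\|_2+\|e^{\xi/2}\hat F'\|_2,\qquad [F]\lesssim\|\xi^{15/16}e^{\xi/2}\hat F\|_2 .
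\]
If $F\in Y_1$, then $\hat F(0)=0$, and so $|\hat F(\xi)|\lesssim\xi^{1/2}\|F\|_{Y_1}$.

\subsection{Linear estimates}
We need a right inverse of
\[
P=\Lambda-\omega-ib\,y\partial_y .
\]
Let $\Phi(\xi)=\xi^\alpha/\alpha-\omega\log\xi$. Its critical point is $\kappa=\omega^{1/\alpha}=\omega(1+o(1))$. For a function $f$ on $(0,\infty)$, the solution of $ibg'+\Phi'g=f$ that vanishes at infinity is
\begin{equation}\label{eq:g}
g(\xi)=\frac ib\int_\xi^\infty e^{i(\Phi(\xi)-\Phi(\eta))/b}f(\eta)\,d\eta .
\end{equation}
We define
\begin{equation}\label{eq:G}
\cG f(y)=\int_0^\infty g(\xi)\frac{\sin y\xi}{\xi}\,d\xi=\frac ib\int_0^\infty e^{-i\Phi(\eta)/b}k(y,\eta)f(\eta)\,d\eta,
\end{equation}
where $k(y,\eta)=\int_0^\eta e^{i\Phi(\xi)/b}\sin(y\xi)\,\xi^{-1}d\xi$, and we put $GF=\cG\hat F$. Since $y\partial_y(\xi^{-1}\sin y\xi)=\partial_\xi\sin y\xi$, an integration by parts gives $PGF=F$ for $F\in Y$. The formal limit of $G$ as $\eps\to0$ is
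\[
G_0F(y)=\int_0^\infty\hat F(\xi)\frac{\sin y\xi}\xi\,d\xi ,\qquad\text{for instance } G_0\phi=\arctan y .
\]

\begin{lemma}\label{l:G}
For every $f$,
\begin{equation}\label{eq:G1}
\eps^{-1/8}\|\cG f\|_X+[\cG f]\lesssim\eps^{-2}\|\la\xi\ra^{-\eps}e^{\xi/2}f\|_2 .
\end{equation}
If $f$ vanishes for $\xi>1/10$, then also
\begin{equation}\label{eq:G2}
\|\cG f\|_X\lesssim\eps^{-3/2}\|f\|_1,\qquad[\cG f]\lesssim\eps^{-2}\|\xi^{7/16}f\|_1,\qquad|\cG f(y)|\lesssim\eps^{-2}|y|\,\|\xi f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
We claim that for $x\in\R$ and every compact interval $I\subset(0,\infty)$,
\begin{equation}\label{eq:vdc}
\Big|\int_Ie^{i(x\xi+\Phi(\xi)/b)}\frac{d\xi}\xi\Big|\lesssim
\begin{cases}\eps^{1/3}&\text{always},\\ \eps^{1/2}&\text{if }I\subset(0,1/10].\end{cases}
\end{equation}
In the variable $r=\log\xi$ the phase is $H(r)=xe^r+(e^{\alpha r}/\alpha-\omega r)/b$, and
\[
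H'''-(1+\alpha)H''+\alpha H'=-\alpha\omega/b,\qquad H''-H'=(\omega-\eps e^{\alpha r})/b .
\]
Hence at each point one of $|H'|,|H''|,|H'''|$ is at least $c/\eps$. If $e^r\le1/10$, this is true for one of the first two. For $j=1,2,3$ and $c'\in\R$, the function $H^{(j)}-c'$ is a nontrivial real combination of $1,e^{\alpha r},e^r$, so it has at most two zeros. We can therefore cut $I$ into a bounded number of intervals, on each of which $H'$ is monotone and $|H^{(j)}|\ge c/\eps$ for a fixed $j$. By van der Corput's lemma \cite[Ch.~VIII]{Stein}, such an interval contributes $O(\eps^{1/j})$. This proves \eqref{eq:vdc}.

Let $y=x+i\sigma\in\mathcal D$ and $j\in\{0,1\}$. On $(0,\eta)$ the supremum and the variation of $\xi^je^{\pm\sigma\xi}$ are $O(\eta^je^{\eta/2})$. So \eqref{eq:vdc} gives $|\partial_y^jk|\lesssim\eps^{1/3}\eta^je^{\eta/2}$. For $\eta\ge1$, taking absolute values on $(1,\eta)$ gives $|\partial^j_yk|\lesssim\eta^{j-1}e^{\eta/2}$. By interpolation,
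\[
\|k(\cdot,\eta)\|_X\lesssim\la\eta\ra^{1/8}\min(\eps^{1/3},\eta^{-1})\,e^{\eta/2}.
\]
Since $\|\la\eta\ra^{1/8+\eps}\min(\eps^{1/3},\eta^{-1})\|_2\lesssim\eps^{1/8}$, the bound for $\|\cG f\|_X$ in \eqref{eq:G1} follows from \eqref{eq:G}. For $\eta\le1/10$ we get in the same way $\|k(\cdot,\eta)\|_X\lesssim\eps^{1/2}$, and trivially $|k|\lesssim|y|\eta$. These give the first and third bounds in \eqref{eq:G2}.

For the seminorm we use $[\cG f]\lesssim\|\xi^{-1/16}e^{\xi/2}g\|_2$. With $f_1=\la\xi\ra^{-\eps}e^{\xi/2}|f|$, formula \eqref{eq:g} gives
\[
e^{\xi/2}|g|\lesssim b^{-1}\la\xi\ra^\eps\,(e^{-|\cdot|/4}*f_1).
\]
The convolution is bounded in $L^2\cap L^\infty$ by $C\|f_1\|_2$, which completes \eqref{eq:G1}. The second bound in \eqref{eq:G2} follows from $|g(\xi)|\le b^{-1}\int_\xi^\infty|f|$ and Minkowski's inequality.
\end{proof}

For decaying right-hand sides the large factor disappears.

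\begin{proposition}\label{p:G}
For $F\in Y_1$ and real $y$,
\begin{gather}
\|G_0F\|_X+[GF]+\eps^{-1/8}\|(G-G_0)F\|_X\lesssim\|F\|_{Y_1},\label{eq:G3}\\
|G_0F(y)|+|(G_0F)'(y)|\lesssim\la y\ra^{-1/2}\|F\|_{Y_1}.\label{eq:G4}
\end{gather}
Moreover,
\begin{equation}\label{eq:G5}
\|G\phi\|_X\lesssim L,\qquad[G\phi]\lesssim\eps^{-1/16},\qquad\|V(G\phi-\arctan y)\|_{Y_1}\lesssim\eps^{1/8}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f=\hat F$, where either $\|F\|_{Y_1}=1$ or $F=\phi$. In both cases $e^{\xi/2}f$ and $e^{\xi/2}f'$ are bounded in $L^2$. Note that $\|\sin(y\xi)\|_X\lesssim\la\xi\ra^{1/8}e^{\xi/2}$.

For $F\in Y_1$ this and $|f|\lesssim\xi^{1/2}$ bound $\|G_0F\|_X$. Also $G_0F\to0$ at $\pm\infty$, since $f/\xi\in L^1$, and $y(G_0F)'=-\int f'\sin(y\xi)\,d\xi$ is bounded in $L^2\cap L^\infty(\R)$. This gives \eqref{eq:G4}.

Next we approximate $g$ by $mf$, where
\[
m=\frac{1-\chi_\kappa}{\Phi'},\qquad\chi_\kappa=\chi\big(\eps^{-3/2}(\xi-\kappa)\big),\qquad d=|\xi-\kappa|+\eps^{3/2}.
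\]
We have $\xi\Phi'=\xi^\alpha-\omega$ and $\xi^2\Phi''=\omega-\eps\xi^\alpha$. On $(0,1]$, moreover, $|\xi^\alpha-\omega|\gtrsim|\xi-\kappa|$ and $|\xi^\alpha-\xi|\lesssim\eps$. It follows that
\begin{gather*}
|m|\lesssim\xi/d,\qquad|m-1|\lesssim\eps/d,\qquad|m'|\lesssim\eps/d^2\qquad(\xi\le1),\\
|m|+|m'|\lesssim\la\xi\ra^\eps,\qquad|m-1|\lesssim\eps\,\xi^{1/8}\qquad(\xi\ge1/10).
\end{gather*}
Now $ib(mf)'+\Phi'mf=f+r$ with $r=(ibm'-\chi_\kappa)f+ib\,mf'$. Let $r_1,r_2$ be the restrictions of these two summands to $(0,1/10]$, and let $r_3=r-r_1-r_2$. Then
\[
GF=w_0-\cG r_1-\cG r_2-\cG r_3,\qquad w_0=\int_0^\infty mf\,\frac{\sin y\xi}\xi\,d\xi .
\]
Since $\|\xi^{15/16}/d\|_{L^2(0,1)}\lesssim1$, we have $[w_0]\lesssim1$ and $\|r_2\|_1\lesssim\eps^2$. Applying \eqref{eq:G2} to $r_2$ and \eqref{eq:G1} to $r_3$, we find
\[
\|\cG(r_2+r_3)\|_X\lesssim\eps^{1/8},\qquad[\cG(r_2+r_3)]\lesssim1 .
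\]
For $r_1$ we use $|r_1|\lesssim\eps^3|f|/d^2$ and $\int_0^1\eps^3\xi^pd^{-2}\,d\xi\lesssim\eps^{3/2+p}$ for $0\le p\le1$.

If $F\in Y_1$, then \eqref{eq:G2} gives $\|\cG r_1\|_X\lesssim\eps^{1/2}$ and $[\cG r_1]\lesssim1$. In addition
\[
\|w_0-G_0F\|_X\lesssim\int_0^1\frac{\eps}{\xi^{1/2}d}\,d\xi+\eps\int_1^\infty\xi^{-3/4}e^{\xi/2}|f|\,d\xi\lesssim\eps^{1/2}L .
\]
This proves \eqref{eq:G3}.

If $F=\phi$, then \eqref{eq:G2} gives $\|\cG r_1\|_X\lesssim1$, $[\cG r_1]\lesssim\eps^{-1/16}$ and $|\cG r_1|\lesssim\eps^{1/2}|y|$. Since $\int_0^1d^{-1}\lesssim L$, we also have $\|w_0\|_X\lesssim L$ and $|w_0-\arctan y|\lesssim\eps L|y|$. This yields the first two bounds in \eqref{eq:G5}. It also yields $|G\phi-\arctan y|\lesssim\eps^{1/8}+\min(L,\eps^{1/2}|y|)$ on $\mathcal D$, which implies the third.
\end{proof}

The next identity measures the radiation.

\begin{lemma}\label{l:rad}
$\im\la G\phi,V\phi\ra=\pi^2\omega\,(1+o(1))$.
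\end{lemma}

\begin{proof}
Let $f=e^{-\xi}$ and let $g$ be as in \eqref{eq:g}. By Fubini, $\la G\phi,V\phi\ra=\pi\int gf$. The equation for $g$ gives $\frac b2(|g|^2)'=-f\im g$. Hence $\im\la G\phi,V\phi\ra=\frac{\pi b}2|g(0+)|^2$, where
\[
|g(0+)|:=\lim_{\xi\to0}|g(\xi)|=\frac\kappa b\Big|\int_0^\infty e^{-i\frac\omega b(\zeta^\alpha/\alpha-\log\zeta)}e^{-\kappa\zeta}\,d\zeta\Big| .
\]
Here $\omega/b\approx\eps^{-1}$. The only critical point is $\zeta=1$, with second derivative $\alpha$. By stationary phase, a smooth cutoff to a fixed neighborhood of it contributes a term of modulus $(2\pi b/\omega)^{1/2}(1+o(1))$. The rest is $O(b/\omega)$ after one integration by parts, because $e^{-\kappa\zeta}\zeta/(\zeta^\alpha-1)$ vanishes at $0$ and $\infty$ and has variation $O(\kappa^{-\eps})=O(1)$ away from $\zeta=1$. Since $\kappa/\omega\to1$, the claim follows.
\end{proof}

Finally we need the nondegeneracy of $W$. It is known \cite{LS,SWZ}, and the odd case has a short proof.

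\begin{lemma}\label{l:A}
The operator $\mathcal AF=F-VG_0F+\la F,\phi\ra V\phi$ is invertible on $Y_1$, and $\la\mathcal AF,\phi\ra=\frac\pi4\la F,\phi\ra$.
\end{lemma}

\begin{proof}
The identity follows from $\la G_0F,V\phi\ra=\pi\int\hat Fe^{-\xi}=\la F,\phi\ra$ and $\la V\phi,\phi\ra=\pi/4$. By \eqref{eq:G3}, the Arzel\`a--Ascoli theorem and the decay of $V$, the operator $VG_0$ is compact on $Y_1$. So it suffices to prove injectivity. If $\mathcal AF=0$, then $\la F,\phi\ra=0$ and $(1+y^2)F=2G_0F$. Thus $f=\hat F$ solves $f-f''=2f/\xi$ on $(0,\infty)$, and so does $\xi e^{-\xi}$. Their Wronskian is constant and integrable, hence zero. Therefore $F$ is a multiple of $V\phi$, and $\la F,\phi\ra=0$ forces $F=0$.
\end{proof}

\section{Reduction to a scalar equation}\label{s:reduction}
Let $O(\beta)$ be the rotation by the angle $\beta$ about $e_2=(0,1,0)$,
\begin{equation}\label{eq:O}
O(\beta)v=v+\sin\beta\,(v_3,0,-v_1)-(1-\cos\beta)(v_1,0,v_3).
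\end{equation}
With $\vartheta=\pi-2\arctan y$ we have $W=O(\vartheta)Q$, $\sin\vartheta=2\phi$, $\cos\vartheta=1-V$ and $\vartheta'=-V$. We look for $U$ in the form
\begin{equation}\label{eq:ansatz}
U=O(\vartheta)\Psi(w),\qquad\Psi(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2},
\end{equation}
where $w\in X$ is small and odd. The first and third components of $\Psi(w)$ extend to $\mathcal D$ as
\[
p=\frac{w+\bar w}{1+w\bar w},\qquad q=\frac{1-w\bar w}{1+w\bar w}.
\]
For $z=y+h$ and $\beta=\vartheta(z)-\vartheta(y)$ define
\begin{equation}\label{eq:SC}
\begin{split}
\cS f(y)&=\int\sin\beta\,f(z)K(h)\,dh=-V(y)\int\frac{1+yz}{1+z^2}f(z)\,\frac{c_\alpha|h|^\eps}h\,dh,\\
\cC f(y)&=\int(1-\cos\beta)f(z)K(h)\,dh=V(y)\int\frac{f(z)}{1+z^2}\,c_\alpha|h|^\eps\,dh .
\end{split}
\end{equation}
The operator $\cS$ reverses parity and $\cC$ preserves it.

\begin{proposition}\label{p:reduction}
For $U$ as in \eqref{eq:ansatz}, on the real line,
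\begin{equation}\label{eq:reduction}
b\,yU'+U\wedge(\Lambda U+\omega Q)=O(\vartheta)\,d\Psi_w[i\mathcal E(w)],
\end{equation}
where
\begin{align*}
\mathcal E(w)&=Pw-Vw-(\omega-ib)\phi-\tfrac12\cS1+\cN_1(w)+\cN_2(w),\\
\cN_1(w)&=\omega Vw-\tfrac12\big(\cS(q-1)-\cC p\big)+\tfrac12w^2(\cS q-\cC p)-w(\cS p+\cC q-V),\\
\cN_2(w)&=\int\frac{(w-w_h)^2\,\bar w_h}{1+w_h\bar w_h}K(h)\,dh+(\omega+ib)\phi w^2 .
\end{align*}
\end{proposition}

\begin{proof}
For $v\in\R^3$ we have $\Psi(w)\wedge v=d\Psi_w[i\Theta(v)]$, where
\[
\Theta(v)=\tfrac12(v_1+iv_2)-v_3w-\tfrac12(v_1-iv_2)w^2 .
\]
This is the usual form of an infinitesimal rotation in stereographic coordinates. We apply $O(-\vartheta)$ to the three terms on the left of \eqref{eq:reduction}.

First, $O(-\vartheta)U'=d\Psi_w[w']+\vartheta'e_2\wedge\Psi(w)=d\Psi_w[w'-\frac V2(1+w^2)]$. So $b\,yU'$ contributes $-ib\,yw'+ib\phi(1+w^2)$ to $\mathcal E$.

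Second, $O(-\vartheta)Q=(-2\phi,0,1-V)$. So $\omega U\wedge Q$ contributes $-\omega\phi(1-w^2)-\omega(1-V)w$.

Third, $O(-\vartheta)(U\wedge\Lambda U)=-\int\Psi(w)\wedge O(\beta)\Psi(w_h)K(h)\,dh$, and
\[
-\Theta(\Psi(w_h))=\frac{(w-w_h)(1+w\bar w_h)}{1+|w_h|^2}=w-w_h+\frac{(w-w_h)^2\bar w_h}{1+|w_h|^2}.
\]
This produces $\Lambda w$ and the integral in $\cN_2$. The other two terms of \eqref{eq:O} produce
\[
-\tfrac12(1-w^2)(\cS q-\cC p)-w(\cS p+\cC q).
\]
The sum of all contributions is $\mathcal E(w)$.
\end{proof}

\section{Nonlinear estimates I: the fixed point}\label{s:I}

\begin{lemma}\label{l:N}
We have $\|\cS1\|_{Y_1}\lesssim\eps$ and $\la\cS1,\phi\ra=-\frac\pi2\eps(1+o(1))$. If $w,\tilde w$ are odd and $\rho=\|w\|_X+\|\tilde w\|_X$ is small, then
\begin{align}
\|\cN_1(w)-\cN_1(\tilde w)\|_{Y_1}&\lesssim(\eps+\rho)\|w-\tilde w\|_X,\label{eq:N1}\\
\|\cN_2(w)-\cN_2(\tilde w)\|_Y&\lesssim\rho\,(\eps+[w]+[\tilde w])\|w-\tilde w\|_X .\label{eq:N2}
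\end{align}
Also $\cN_1(0)=\cN_2(0)=0$.
\end{lemma}

\begin{proof}
Let $\cS_0,\cC_0$ be given by \eqref{eq:SC} with $1/\pi$ in place of $c_\alpha|h|^\eps$, and with a principal value at $h=0$. We claim that for $f\in X$ and $y\in\mathcal D$,
\begin{equation}\label{eq:SCbound}
|\cS f|+|\cC f|+\eps^{-1}|(\cS-\cS_0)f|+\eps^{-1}|(\cC-\cC_0)f|\lesssim\la y\ra^{-7/4}\|f\|_X .
\end{equation}
The weights $c_\alpha|h|^\eps$ and $\eps^{-1}(c_\alpha|h|^\eps-1/\pi)$ are even and $O(|h|^{1/16}+|h|^{-1/16})$. This settles the terms with $\cC$. For those with $\cS$, on $|h|\le1$ we have $\frac{1+yz}{1+z^2}f(z)=f(y)+O(|h|^{1/8}\|f\|_X)$, and $f(y)$ drops out by oddness. On $|h|\ge1$ we use $\int_{|h|\ge1}\la y\ra\la z\ra^{-1}|h|^{-15/16}dh\lesssim\la y\ra^{1/4}$. This proves \eqref{eq:SCbound}.

By Cauchy's theorem, $\cC_01=V$ and $\cC_0f=0$ for odd $f$. Since $\frac{1+yz}{h(1+z^2)}=\frac1h-\frac z{1+z^2}$, also $\cS_01=0$. Thus $\cS1$, $\cC1-V$ and $\cC p$ each gain a factor $\eps$ in \eqref{eq:SCbound}. Apart from $\omega Vw$, the remaining terms of $\cN_1$ are at least quadratic in $w$, because $q-1$ is. As $X$ is an algebra, we obtain the bound for $\cS1$ and \eqref{eq:N1}.

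For \eqref{eq:N2} put $r=\bar w/(1+w\bar w)$, define $\tilde r$ likewise, and write $\delta_hf=f_h-f$. The integrand of the difference is
\[
\big(\delta_h(w+\tilde w)\,\delta_h(w-\tilde w)\,r_h+(\delta_h\tilde w)^2(r-\tilde r)_h\big)K(h).
\]
In each product we measure the first factor in $Y$ and the others in $L^\infty$. This gives the bound
\[
\rho\,([w]+[\tilde w])\|w-\tilde w\|_X\,|h|^{15/16}\min(1,|h|^{1/8})|h|^{-1-\alpha},
\]
which is integrable uniformly for $31/32\le\alpha<1$. For the last term of $\cN_2$ we use $\phi\in Y$.

Finally let $e=O(\vartheta)(1,0,0)$. Then $\cS1=-e\cdot\Lambda W$ and $yW'=-2\phi e$. The energy of $W(\cdot/\lambda)$ is $\lambda^\eps E$, with $E=4\pi\int_0^\infty\xi^\alpha e^{-2\xi}d\xi=\pi+o(1)$. Differentiating at $\lambda=1$ gives $\la\cS1,\phi\ra=\frac12\int yW'\cdot\Lambda W=-\frac12\eps E$.
\end{proof}

\begin{proposition}\label{p:fixed}
For each $(\omega,b)$ in \eqref{eq:box} there are $\mu\in\C$, $F_1\in Y_1$ and $F_2\in Y$ with
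\begin{equation}\label{eq:ball}
\|F_1\|_{Y_1}\le\eps L,\qquad\|F_2\|_Y\le\eps^{47/16}L^3
\end{equation}
such that $w=(\omega-ib)G\phi+GF_1+GF_2$ solves $\mathcal E(w)=\mu V\phi$. Moreover $\|w\|_X\lesssim\eps L$,
\begin{equation}\label{eq:wexp}
\|w-\omega G\phi-G_0F_1\|_X\lesssim\eps^{17/16}L^3,\qquad\mu=\eps-2\omega+o(\eps).
\end{equation}
The number $\mu$ and the values $w(y)$ depend continuously on $(\omega,b)$.
\end{proposition}

\begin{proof}
Since $Pw=(\omega-ib)\phi+F_1+F_2$, it suffices to solve
\begin{equation}\label{eq:fp}
F_1=\mathcal A^{-1}\big(\tfrac12\cS1+V(w-G_0F_1)-\cN_1(w)\big),\qquad F_2=-\cN_2(w),
\end{equation}
and to set $\mu=-\la F_1,\phi\ra$.

Assume \eqref{eq:ball} and let $w_1=w-GF_2$. By \eqref{eq:G1} and Proposition \ref{p:G},
\[
\|w_1\|_X\lesssim\eps L,\quad[w_1]\lesssim\eps^{15/16},\quad\|GF_2\|_X\lesssim\eps^{17/16}L^3,\quad[GF_2]\lesssim\eps^{15/16}L^3,
\]
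and the first estimate in \eqref{eq:wexp} holds. By \eqref{eq:G5} and \eqref{eq:N1}, the argument of $\mathcal A^{-1}$ in \eqref{eq:fp} equals
\begin{equation}\label{eq:arg}
\tfrac12\cS1+\omega V\arctan y+o(\eps)\quad\text{in }Y_1,
\end{equation}
so it is $O(\eps)$. Applying \eqref{eq:N2} to the pairs $(w_1,0)$ and $(w,w_1)$ gives
\[
\|\cN_2(w)\|_Y\lesssim\eps^{47/16}L^2+\eps^3L^7 .
\]
Hence the right-hand side of \eqref{eq:fp} maps the set \eqref{eq:ball} into itself.

We measure differences in the norm $\|F_1\|_{Y_1}+L\eps^{-15/8}\|F_2\|_Y$. Two pairs at distance $D$ give functions $w$ that differ by $O(D)$ in $X$, and functions $w-G_0F_1$ that differ by $O((\eps^{1/8}+L^{-1})D)$. By Lemma \ref{l:N}, their images are at distance
\[
\lesssim\big(\eps^{1/8}+L^{-1}+\eps L+L\eps^{-15/8}\cdot\eps L\cdot\eps^{15/16}L^3\big)D=o(1)D .
\]
So there is a unique fixed point in \eqref{eq:ball}. We pair \eqref{eq:arg} with $\phi$ and use Lemma \ref{l:A} and $\la\arctan y,V\phi\ra=\pi/2$. The result is $-\frac\pi4\mu=-\frac\pi4\eps+\frac\pi2\omega+o(\eps)$, which completes \eqref{eq:wexp}.

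For the continuity let $(\omega^j,b^j)\to(\omega,b)$, with $\eps$ fixed. Along any subsequence, a further subsequence of the fixed points converges weakly in $Y_1\times Y$ to a pair satisfying \eqref{eq:ball}. By \eqref{eq:g} and \eqref{eq:G}, $w^j$ converges boundedly and locally uniformly in $\mathcal D$ to the corresponding $w$. By dominated convergence, $\cN_1(w^j)$ and $\cN_2(w^j)$ converge pointwise. So the limit solves \eqref{eq:fp}, and by uniqueness it is the fixed point for $(\omega,b)$.
\end{proof}

\section{Nonlinear estimates II: the mass balance}\label{s:II}
Let $w$ be as in Proposition \ref{p:fixed}, let $U$ be as in \eqref{eq:ansatz}, and put $Z=U_1+iU_2$ and $\chi_\eps(y)=\chi(\eps y)$. We test the third component of \eqref{eq:reduction} with $\chi_\eps$ and call the result $\mathcal M$:
\[
\mathcal M=b\int\chi_\eps\,yU_3'+B(Z),\qquad B(Z)=\im\int\chi_\eps\bar Z\Lambda Z .
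\]

\begin{proposition}\label{p:mass}
$\mathcal M=2\pi b-4\pi^2\omega^2+o(\eps^2)$.
\end{proposition}

\begin{proof}
We have $1-U_3=V+O(|w||\phi|+|w|^2)$ and $|w|\lesssim\eps L$. Hence
\[
\int\chi_\eps\,yU_3'=\int(y\chi_\eps)'(1-U_3)=2\pi+O(\eps L^2).
\]
It remains to compute $B(Z)$. Put $z=\omega G\phi$ and $Z_0=2\phi+2z$.

\emph{Step 1: $B(Z)=B(Z_0)+o(\eps^2)$.} Let $\mathcal Tf(y)=\int(\chi_\eps(y)-\chi_\eps(y+h))f(y+h)K(h)\,dh$. Symmetrizing gives $B(Z)=-\frac12\im\int\bar Z\,\mathcal TZ$. The kernel of $\mathcal T$ is real and antisymmetric, so
\begin{equation}\label{eq:Bdiff}
B(Z)-B(Z_0)=-\tfrac12\im\int\overline{(Z+Z_0)}\,\mathcal T(Z-Z_0).
\end{equation}
We use two bounds:
\begin{equation}\label{eq:T}
|\mathcal Tf(y)|\lesssim\la\eps y\ra^{-1-\alpha}\cdot
\begin{cases}\eps L\,\|f\|_{C^{1/8}(\R)},&\\ \eps^2\|f\|_1&\text{if }\supp f\subset\{|y|\le1/(2\eps)\}.\end{cases}
\end{equation}
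The second holds because only $|h|\gtrsim\eps^{-1}\la\eps y\ra$ contributes. The same reason gives the first for $|y|\ge4/\eps$. Let $|y|\le4/\eps$. On $|h|\le1$ the factor in front of $K$ is $-\chi_\eps'(y)f(y)h+O(\eps|h|^{9/8}\|f\|_{C^{1/8}})$, and the odd term drops out. On $|h|\ge1$ we use $\int_{|h|\ge1}\min(1,\eps|h|)K\lesssim\eps L$.

From \eqref{eq:ansatz}, $Z=2\phi+2w-Vp+(q-1)(2\phi+w)$. So by \eqref{eq:wexp},
\[
Z-Z_0=2G_0F_1-Vp+O(\eps^{17/16}L^3)\quad\text{in }C^{1/8}(\R).
\]
Let $Z_1=\chi(\eps^{1/2}y)(2G_0F_1-Vp)$. Then $\|Z_1\|_1\lesssim\eps^{1/2}L$, and \eqref{eq:G4} gives $\|Z-Z_0-Z_1\|_{C^{1/8}}\lesssim\eps^{17/16}L^3$. By \eqref{eq:T},
\[
|\mathcal T(Z-Z_0)|\lesssim\eps^{33/16}L^4\la\eps y\ra^{-1-\alpha}.
\]
As $|Z|+|Z_0|\lesssim\la y\ra^{-1}+\eps L$, the quantity \eqref{eq:Bdiff} is $O(\eps^{33/16}L^5)$.

\emph{Step 2: $B(Z_0)=-4\pi^2\omega^2+o(\eps^2)$.} From $Pz=\omega\phi$ we get $\Lambda z=\omega(\phi+z)+ib\,yz'$. Hence
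\[
\tfrac14B(Z_0)=-\omega\int\chi_\eps\Lambda\phi\,\im G\phi+b\re\int\chi_\eps(\phi+\bar z)\,yz' .
\]
Integrating by parts and using $|z|\lesssim\eps L$, the last term is $O(b\eps L^2)$. Next, $\Lambda\phi=\Gamma(1+\alpha)\im(1-iy)^{-1-\alpha}$, which equals $V\phi$ at $\alpha=1$. Differentiating in $\alpha$ shows that $|\chi_\eps\Lambda\phi-V\phi|\lesssim\eps\la y\ra^{-7/4}$. By \eqref{eq:G5}, $\|\la y\ra^{-1}\im G\phi\|_{L^2(\R)}\lesssim\eps^{1/8}$. So replacing $\chi_\eps\Lambda\phi$ by $V\phi$ costs $O(\eps^{17/8})$, and Lemma \ref{l:rad} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profile}]
By \eqref{eq:reduction},
\begin{equation}\label{eq:Mmu}
\mathcal M=\int\chi_\eps\,Q\cdot O(\vartheta)\,d\Psi_w[i\mu V\phi].
\end{equation}
In particular $(\re\mu,\mathcal M)$ is continuous on the rectangle \eqref{eq:box}. By \eqref{eq:wexp}, $\re\mu>0$ for $\omega=\eps/4$ and $\re\mu<0$ for $\omega=\eps$. By Proposition \ref{p:mass}, $\mathcal M<0$ for $b=\eps^2/4$ and $\mathcal M>0$ for $b=8\eps^2$. The Poincar\'e--Miranda theorem gives $(\omega,b)$ with $\re\mu=\mathcal M=0$. At this point $i\mu$ is real. Since $d\Psi_w[1]=(2,0,0)+O(|w|)$, \eqref{eq:Mmu} becomes
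\[
0=\im\mu\,\Big(4\int\chi_\eps V\phi^2+O(\eps L)\Big)=\im\mu\,(\pi+o(1)).
\]
Thus $\mu=0$ and $U$ solves \eqref{eq:profile}. The asymptotics of $\omega$ and $b$ follow from \eqref{eq:wexp} and Proposition \ref{p:mass}. Also $|U-W|\lesssim\eps L$, and $U(0)=-Q$ because $w(0)=0$.

From now on constants may depend on $s$. For $|y|\ge1$ let $U_y=\chi(4(\cdot-y)/|y|)\,U$. Splitting $U=U_y+(U-U_y)$ gives
\begin{equation}\label{eq:loc}
|\Lambda U^{(j)}(y)|\lesssim\|U_y^{(j)}\|_\infty^\eps\|U_y^{(j+1)}\|_\infty^\alpha+|y|^{-j-\alpha}.
\end{equation}
We show by induction on $k$ that $|U^{(j)}|\lesssim\la y\ra^{-\min(j,k)}$ for all $j$. For $k=0$ this is Cauchy's estimate, since $U$ is bounded and holomorphic in $\mathcal D$. If it holds for $k$, then by \eqref{eq:loc} $\Lambda U^{(j)}$ obeys the same bound. Differentiating \eqref{eq:profile} $j$ times, we see that $yU^{(j+1)}$ does too. This is the claim for $k+1$. One more use of \eqref{eq:loc} gives \eqref{eq:symbol}.

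The first two components of \eqref{eq:profile} now read $b\,yZ'-i\omega Z=O(|y|^{-\alpha})$. As $Z$ is odd, integration gives $Z=A\sgn(y)|y|^{i\nu}+O(|y|^{-\alpha})$. Suppose $A=0$. Then $Z\in H^1$, and $1-U_3=O(|y|^{-2\alpha})$ because $U_3>0$ for large $|y|$. Integrating the third component of \eqref{eq:profile} yields
\[
b\int(1-U_3)=-\im\int\bar Z\Lambda Z=0 .
\]
This contradicts $U(0)=-Q$.
\end{proof}

\section{Nonlinear estimates III: the flow near the profile}\label{s:III}
Fix $s$ and $U,\omega,b$ as in Theorem \ref{th:profile}. Constants may now depend on $s$ and $n$. We move the blow-up time to $0$, and for $t<0$ we set
\[
\lambda=(\alpha b|t|)^{1/\alpha}=e^{-b\tau},\qquad\text{so that}\quad d\tau=\lambda^{-\alpha}dt,\quad-\omega\tau=\nu\log\lambda .
\]
Suppose that $\partial_tv=-v\wedge\Lambda v+f$ on the line, and write
\begin{equation}\label{eq:ssv}
v(x,t)=R_{-\omega\tau}(U+\psi)(x/\lambda,\tau),\qquad F(y,\tau)=\lambda^\alpha R_{\omega\tau}f(\lambda y,t).
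\end{equation}
By \eqref{eq:profile},
\begin{equation}\label{eq:psi}
\partial_\tau\psi+b\,y\psi'+\psi\wedge(\Lambda U+\omega Q)+a\wedge\Lambda\psi=F,\qquad a=U+\psi .
\end{equation}
The \emph{linearized equation} is \eqref{eq:psi} with $a=U$ and $F=0$. A smooth solution of either equation is called \emph{regular} if $\psi'$, written in the variables $(x,t)$, lies in $C^1_tH^k_x$ for all $k$. Let $\cH$ be the Hilbert space of maps $\psi:\R\to\R^3$ with
\[
\|\psi\|^2=\big|\psi|_{y=0}\big|^2+\|\psi'\|_2^2+\|\psi''\|_2^2<\infty,\qquad\text{and put}\quad|\psi|_*=\|\la y\ra^{-1}\psi\|_\infty .
\]
We have $|\psi_h-\psi|\lesssim\min(|h|,|h|^{1/2})\|\psi\|$. Hence $\|\Lambda\psi\|_\infty\lesssim\|\psi\|$, and weak convergence in $\cH$ implies convergence in $|\cdot|_*$. By \eqref{eq:symbol} and Hardy's inequality, multiplication by the components of $U$ is bounded on $\cH$, and $C_c^\infty$ is dense in $\cH$.

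\begin{lemma}\label{l:energy}
There is $\eta_0>0$ with the following property. Let $\psi$ be a regular solution on $[0,\tau]$, either of the linearized equation, or of \eqref{eq:psi} with $|\psi|\le2$ and $\|\psi\|\le\eta_0$. Then
\begin{align}
\|\psi(\tau)\|&\le e^{C\tau}\big(\|\psi(0)\|+\sup\|F\|\big),\label{eq:E1}\\
\|\psi(\tau)\|^2&\le e^{-b\tau/2}\|\psi(0)\|^2+|\psi(\tau)|_*^2+C\int_0^\tau e^{-b(\tau-\sigma)/2}\big(|\psi(\sigma)|_*^2+\|F(\sigma)\|^2\big)d\sigma.\label{eq:E2}
\end{align}
\end{lemma}

\begin{proof}
For $j=1,2$,
\begin{multline}\label{eq:energyid}
\tfrac12\tfrac d{d\tau}\|\psi^{(j)}\|_2^2+(j-\tfrac12)b\|\psi^{(j)}\|_2^2=\int\big(F^{(j)}-a\wedge\Lambda\psi^{(j)}\big)\cdot\psi^{(j)}\\
-\sum_{l=1}^j\binom jl\int\big(a^{(l)}\wedge\Lambda\psi^{(j-l)}+\psi^{(j-l)}\wedge\Lambda U^{(l)}\big)\cdot\psi^{(j)} .
\end{multline}
By Lemma \ref{l:skew}, the part $\psi$ of $a$, if present, contributes $O(\eta_0^\alpha\|\psi\|^2)$.

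Each term containing $U$ has the form $\int\mathcal K\psi\cdot\psi^{(j)}$ with a compact operator $\mathcal K:\cH\to L^2$. For the terms in the sum this follows from \eqref{eq:symbol} and Rellich's theorem, since $\alpha<1$. For $U\wedge\Lambda\psi^{(j)}$ we use Lemma \ref{l:skew}. It gives an operator with kernel $(U(y)-U(z))K(y-z)$. This kernel is $O(|y-z|^{-\alpha})$, and its $L^1_z$ norm is $O(\la y\ra^{-\alpha})$. By Schur's test the operator is a norm limit of Hilbert--Schmidt operators.

For every $\gamma>0$, compactness gives $\|\mathcal K\psi\|_2\le\gamma\|\psi\|+C_\gamma|\psi|_*$. For small $\gamma$ and $\eta_0$ we conclude that
\[
\tfrac d{d\tau}\|\psi'\|_{H^1}^2\le-\tfrac b2\|\psi'\|_{H^1}^2+C|\psi|_*^2+C\|F\|^2 .
\]
This gives \eqref{eq:E2}. Together with $|\partial_\tau\psi|\lesssim\|\psi\|+\|F\|$ at $y=0$, it gives \eqref{eq:E1}.
\end{proof}

In the variables $(x,t)$ the linearized equation has no transport term, and cutting off $K$ near $0$ turns it into an ODE in $\cH$. The identity \eqref{eq:energyid}, used for all $j\ge1$, gives bounds that do not depend on the cutoff. So regular solutions exist for data in $C_c^\infty$. By density we obtain a semigroup $S(\tau)$ on $\cH$ whose orbits satisfy \eqref{eq:E1} and \eqref{eq:E2}. Every solution in $L^\infty_{loc}\cH$ is such an orbit. Indeed, \eqref{eq:energyid} with $j=1$ holds at this regularity, and since $\|\Lambda\psi\|_{L^2+L^\infty}\lesssim\|\psi'\|_2$, Gronwall's lemma applies to $\|\psi'\|_2+\|\psi\|_{L^2(-1,1)}$.

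By \eqref{eq:profile}, the orbits of $S$ satisfy
\begin{equation}\label{eq:normal}
(\partial_\tau+b\,y\partial_y)(\psi\cdot U)=0 .
\end{equation}
Hence the hyperplane $\cH_0=\{\psi\in\cH:\psi\cdot U=0\text{ at }y=0\}$ is invariant.

\begin{lemma}\label{l:split}
There are $1/5<\delta<\delta'<1/4$, a finite-dimensional space $\cZ\subset\cH_0$ and a bounded linear map $\Pi:\cH\to\cZ$ such that:
\begin{enumerate}
\item On $\cH_0$, $\Pi$ is a projection onto $\cZ$ that commutes with $S(1)$, and $\|S(\tau)(1-\Pi)\|\lesssim e^{-\delta'b\tau}$.
\item $S(1)$ is invertible on $\cZ$, and $e^{-\delta bN}\|(S(N)|_\cZ)^{-1}\|\to0$ as the integer $N\to\infty$.
\item There is a linear $J:\cZ\to C_c^\infty(\R,\R^3)$ with $\Pi Jz=z$ and $Jz\cdot U\equiv0$ for all $z\in\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
If unit vectors $\psi_j$ tend weakly to $0$, then \eqref{eq:E2} gives $\limsup\|S(1)\psi_j\|\le e^{-b/4}$. So the essential norm of $S(1)|_{\cH_0}$ is at most $e^{-b/4}$. Outside the disc of this radius, its spectrum consists of isolated eigenvalues of finite multiplicity. Choose $\delta\in(1/5,1/4)$ so that none of them has modulus $e^{-\delta b}$. Let $\Pi$ be the Riesz projection for those of larger modulus, extended by zero on $\cH_0^\perp$, and let $\cZ$ be its range. The spectral radius formula gives (1) and (2).

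Let $z\in\cZ$, and write $z=S(N)z_N$ with $\|z_N\|\lesssim e^{\delta bN}$. By \eqref{eq:normal},
\[
\|(z\cdot U)'\|_2=e^{-bN/2}\|(z_N\cdot U)'\|_2\to0 .
\]
Since $z\in\cH_0$, it follows that $z\cdot U\equiv0$. Approximate $z$ by $\psi\in C_c^\infty$. Then the fields $\psi-(\psi\cdot U)U$ approximate $z$ as well. So $\Pi$ maps the smooth, compactly supported fields orthogonal to $U$ onto $\cZ$, which is (3).
\end{proof}

\begin{proposition}\label{p:step}
There are an integer $N\ge1$ and constants $M\ge3\|J\|+1$, $C_1$, $c>0$ such that, with $\theta=e^{-\delta bN}$, we have $\|S(N)z\|\ge2\theta\|z\|$ on $\cZ$, and the following holds. Let $0<\eta\le c$ and $\tau_1\le N$. Let $\psi$ be a regular solution of \eqref{eq:psi} on $[0,\tau_1]$ with $|U+\psi|\le1$, with equality at $y=0$, and
\[
\|\psi(0)\|\le M\eta,\qquad\|\Pi\psi(0)\|\le\eta,\qquad\sup\|F\|\le c\eta .
\]
Then $\|\psi\|\le C_1\eta$ on $[0,\tau_1]$. If $\tau_1=N$, then
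\begin{equation}\label{eq:step}
\|\psi(N)\|\le M\theta\eta,\qquad\|\Pi\psi(N)-S(N)\Pi\psi(0)\|\le\theta\eta/2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix any $N$ and $M\ge1$. For small $c$, the first assertion follows from \eqref{eq:E1} by continuity.

Consider solutions $\psi_j$ on $[0,N]$ that satisfy the hypotheses with $\eta_j\le c_j\to0$. The functions $g_j=\psi_j/\eta_j$ are bounded in $L^\infty\cH$, and $\partial_\tau g_j$ is locally bounded. A subsequence converges to some $g$, uniformly in $|\cdot|_*$ and weakly in $\cH$ at each time. Since $\psi_j\to0$ locally uniformly, $g$ solves the linearized equation, so $g(\tau)=S(\tau)g(0)$. At $y=0$ we have $\psi_j\cdot U=-|\psi_j|^2/2$, so $g(0)\in\cH_0$. As $\Pi$ has finite rank,
\[
\Pi g_j(N)-S(N)\Pi g_j(0)\to0 .
\]
Further $\|g(0)\|\le M$ and $\|\Pi g(0)\|\le1$. So $\|g(\tau)\|\lesssim Me^{-\delta'b\tau}+e^{CN}$ by Lemma \ref{l:split}. Passing to the limit in \eqref{eq:E2} gives
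\[
\limsup\|g_j(N)\|\le C\big(Me^{-\delta'bN}+e^{CN}\big),
\]
with $C$ independent of $M$ and $N$.

Now choose $N$ so large that $Ce^{-\delta'bN}\le\theta/4$ and $\|S(N)z\|\ge2\theta\|z\|$ on $\cZ$. Then choose $M\ge3\|J\|+1$ with $Ce^{CN}\le M\theta/4$. For this choice every sequence as above contains a member that satisfies \eqref{eq:step}. Hence \eqref{eq:step} holds for all solutions once $c$ is small.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}
Let $t_0<0$ be close to $0$, with corresponding $\lambda_0$ and $\tau_0$. For $z\in\cZ$ with $\|z\|\le2$ set
\[
\tilde U^z=Q+\chi(16\lambda_0y)(U-Q)+\lambda_0^\delta Jz,\qquad u(x,t_0)=R_{-\omega\tau_0}\frac{\tilde U^z}{|\tilde U^z|}\Big(\frac{\varrho(x)}{\lambda_0}\Big).
\]
Here $|\tilde U^z|\ge1/2$, because $U$ is close to $Q$ for large $|y|$. The datum is smooth, and equals $Q$ for $|\varrho|\ge1/8$. Let $u$ be the maximal solution given by Proposition \ref{p:local}. For $n\ge2$ it is radial by uniqueness, so in all cases we may view it as a function of $(\varrho,t)$. On the line we define
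\[
v=Q+\chi(4\varrho)(u-Q),\qquad f=\partial_tv+v\wedge\Lambda v,
\]
and we define $\psi$ and $F$ by \eqref{eq:ssv}. Then $\psi$ is a regular solution of \eqref{eq:psi}, and $|U+\psi|\le1$ with equality at $y=0$. By \eqref{eq:symbol} and $Jz\cdot U=0$,
\begin{equation}\label{eq:init}
\psi(\tau_0)=\lambda_0^\delta Jz+O(\lambda_0^{2\delta}+\lambda_0^{1/2})\quad\text{in }\cH .
\end{equation}

\begin{lemma}\label{l:force}
Let $\lambda_0$ be small. Suppose that $u$ exists and $\|\psi\|\le\lambda^{1/5}$ for $\tau_0\le\tau<\tau'$, where $\tau'<\infty$. Then $u$ extends beyond $\tau'$. On $[\tau_0,\tau')$ we have $|\nabla u|\le1$ for $|\varrho|\ge1/4$, and
\[
\|f\|_\infty\lesssim1,\qquad\|F\|\lesssim\lambda^\alpha,
\]
with constants independent of $\lambda_0$, $z$ and $\tau'$.
\end{lemma}

\begin{proof}
For $|\varrho|\le1/4$ we have $u=v$, and so
\begin{equation}\label{eq:grad}
|\nabla u|\lesssim(|\varrho|+\lambda)^{-1}+\lambda^{-4/5}.
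\end{equation}
Note that $\int_{t_0}^0\lambda^{-4/5}dt\lesssim1$, since $\alpha>4/5$. The data satisfy $|\nabla u(t_0)|\lesssim|\varrho|^{-1}$. Hence $u(t_0)-Q$ is uniformly bounded in $B^{1/2}_{2,\infty}\subset H^s$.

As long as $|\nabla u|\le1$ for $|\varrho|\ge1/4$, Lemma \ref{l:interior} applies with $\Omega=\{|\varrho|>1/8\}$. It bounds $u-Q$ and $\partial_tu$ uniformly in every $H^k(\{|\varrho|>1/5\})$. Then $|\nabla u|\lesssim|t_0|$ for $|\varrho|\ge1/4$. By continuity these bounds hold on all of $[\tau_0,\tau')$. With \eqref{eq:grad} and Proposition \ref{p:local}, the solution extends beyond $\tau'$.

Let $r=(1-\chi(4\varrho))(u-Q)$, which is bounded in every $H^k(\R^n)$. With $D$ from Lemma \ref{l:radial}, and $D=0$ if $n=1$,
\[
f=(1-\chi(4\varrho))\,Q\wedge\Lambda v-\chi(4\varrho)\,u\wedge\big(D(v-Q)+(-\Delta)^sr\big).
\]
The first term is bounded in $H^2(\R)$, because $v-Q$ is bounded in $L^2(\R)$ and in $H^3(\{|\varrho|>1/5\})$. By \eqref{eq:ssv}, $\|v-Q\|_{H^j}\lesssim\lambda^{1/2-j}$ for $j=1,2$. So on $|\varrho|\le1/2$ both factors of the second term are bounded, and have $H^j$ norm $O(\lambda^{1/2-j})$. Therefore $\|f\|_\infty\lesssim1$ and $\|f^{(j)}\|_2\lesssim\lambda^{1/2-j}$. After rescaling, this gives $\|F\|\lesssim\lambda^\alpha$.
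\end{proof}

\begin{proposition}\label{p:trap}
If $\lambda_0$ is small, there is $z$ such that $u$ exists on $[t_0,0)$ and $\|\psi\|\le\lambda^{1/5}$ for all $\tau\ge\tau_0$.
\end{proposition}

\begin{proof}
Let $\tau_j=\tau_0+jN$, $\eta_j=\lambda_0^\delta\theta^j$ and $a_j(z)=\Pi\psi(\tau_j)/\eta_j$. Define
\[
K_0=\{\|z\|\le2:\|a_0(z)\|\le1\},\qquad K_{j+1}=\{z\in K_j:\|a_{j+1}(z)\|\le1\}.
\]
We claim that for $z\in K_j$ the solution exists up to $\tau_{j+1}$, satisfies $\|\psi\|\le\frac12\lambda^{1/5}$ up to that time, and
\begin{equation}\label{eq:rec}
\|\psi(\tau_{j+1})\|\le M\eta_{j+1},\qquad\|a_{j+1}-\theta^{-1}S(N)a_j\|\le1/2 .
\end{equation}
Indeed, $\|\psi(\tau_j)\|\le M\eta_j$, by \eqref{eq:init} if $j=0$ and by induction otherwise. Let $\tau_j\le\tau\le\tau_{j+1}$. While $\|\psi\|\le\lambda^{1/5}$, Lemma \ref{l:force} gives $\|F\|\le c\eta_j$, since $\alpha>\delta$. Proposition \ref{p:step} then gives $\|\psi\|\le C_1\eta_j\le C_1\theta^{-1}\lambda^\delta$. Since $\delta>1/5$, this is at most $\frac12\lambda^{1/5}$ for small $\lambda_0$. By continuity the solution reaches $\tau_{j+1}$, and \eqref{eq:rec} is \eqref{eq:step}.

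Thus $a_{j+1}$ is defined and continuous on $K_j$, and the sets $K_j$ are compact and nested. It remains to see that they are nonempty. This is clear if $\cZ=\{0\}$. Otherwise consider the open sets
\[
D_j=\{z\in K_j:\|a_l(z)\|<1\text{ for all }l\le j\}.
\]
By \eqref{eq:init}, $a_0$ is uniformly close to the identity, so the Brouwer degree $\deg(a_0,D_0,0)$ is $1$. If $\|a_l\|=1$, then $\|a_{l+1}\|\ge3/2$ by \eqref{eq:rec}. Hence $\|a_j\|=1$ on $\partial D_j$. By \eqref{eq:rec} again, the linear homotopy from $a_{j+1}$ to $\theta^{-1}S(N)a_j$ has no zero on $\partial D_j$. With excision,
\[
\deg(a_{j+1},D_{j+1},0)=\deg(a_{j+1},D_j,0)=\pm\deg(a_j,D_j,0)\ne0 .
\]
So no $K_j$ is empty, and any $z\in\bigcap_jK_j$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take the solution of Proposition \ref{p:trap}. After a time translation, $T=|t_0|$. Constants may now depend on $\lambda_0$.

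By \eqref{eq:grad} and Lemma \ref{l:force}, $\|\nabla u\|_\infty\lesssim\lambda^{-1}$. The reverse bound holds near the blow-up time because $U'\not\equiv0$ and $\|\psi'\|_\infty\to0$. By \eqref{eq:grad}, Lemma \ref{l:interior} applies to $\Omega=\{|\varrho|>d\}$ for each $d>0$. So $u$ extends smoothly to the blow-up time away from $\{\varrho=0\}$.

Let $u_*=R_{\nu\log\lambda}U(\varrho/\lambda)$. The bound (2) is trivial for $|\varrho|\ge\lambda_0$, and it follows from $\|\psi\|\le\lambda^{1/5}$ for $|\varrho|\le\lambda$. In between we use
\[
\partial_t(v-u_*)=-(v-u_*)\wedge\Lambda u_*-v\wedge\Lambda(v-u_*)+f .
\]
The first term is orthogonal to $v-u_*$. Hence $\partial_t|v-u_*|\le\lambda^{-\alpha}\|\Lambda\psi\|_\infty+|f|\lesssim\lambda^{1/5-\alpha}$. Integrating from the time at which $\lambda=|\varrho|$ gives $|v-u_*|\lesssim|\varrho|^{1/5}$. This proves (2). Letting $\lambda\to0$ and using Theorem \ref{th:profile}, we get (3).

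Since $A\ne0$, the mean oscillation of the final map on small balls centered on $\{\varrho=0\}$ is bounded below. So this map is not in $\mathrm{VMO}$, and hence not in $Q+H^{n/2}$. If $\|u(t)\|_{\dot H^{n/2}}$ stayed bounded along a sequence of times tending to the blow-up time, weak compactness and the conservation of mass would put it there. This completes (1).
\end{proof}

\appendix
\section{Elementary estimates}
We write $c_{n,s}|x|^{-n-\alpha}$ for the kernel of $(-\Delta)^s$ on $\R^n$.

\begin{lemma}\label{l:skew}
Let $a:\R^n\to\R^3$ be bounded and Lipschitz, and let $g\in H^1(\R^n,\R^3)$. Then
\[
\int(a\wedge(-\Delta)^sg)\cdot g=-\frac{c_{n,s}}2\iint\frac{\big((a(x)-a(y))\wedge g(y)\big)\cdot g(x)}{|x-y|^{n+\alpha}}\,dx\,dy,
\]
and this is $O(\|a\|_\infty^\eps\|\nabla a\|_\infty^\alpha\|g\|_2^2)$.
\end{lemma}

\begin{proof}
Insert the integral formula for $(-\Delta)^sg$, use $(a\wedge g)\cdot g=0$, and symmetrize in $x,y$. Since $\alpha<1$, the bound follows from Schur's test.
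\end{proof}

\begin{lemma}\label{l:radial}
Let $n\ge2$ and $I=[-1/2,1/2]$, and let $g$ be smooth with support in $I$. For $\varrho\in I$ we have $(-\Delta)^s(g\circ\varrho)=(\Lambda g+Dg)\circ\varrho$, where
\[
\|Dg\|_{L^\infty(I)}\lesssim\|g\|_\infty,\qquad\|Dg\|_{H^j(I)}\lesssim\|g\|_{H^j}\quad(j=0,1,2).
\]
\end{lemma}

\begin{proof}
Let $r=1+\varrho$. In polar coordinates the left-hand side is $\int_{-r}^\infty(g(\varrho)-g(\varrho+h))K_n(r,h)\,dh$, where
\[
K_n(r,h)=c_{n,s}(r+h)^{n-1}\int_{\S^{n-1}}(h^2+\zeta^2)^{-\frac{n+\alpha}2}d\sigma,\qquad\zeta=\sqrt{r(r+h)}\,|\sigma-e_1| .
\]
In this integral and in $\Lambda g$, the part cut out by $1-\chi(8h)$ is a smooth multiple of $g$ plus an operator with smooth kernel. For $|h|\le1/4$, up to a smooth function of $(r,h)$,
\[
K_n(r,h)=c_{n,s}|\S^{n-2}|\int_0^\infty\chi(8\zeta)\Big(1+\frac hr\Big)^{\frac{n-1}2}\Big(1-\frac{\zeta^2}{4r(r+h)}\Big)^{\frac{n-3}2}\frac{\zeta^{n-2}\,d\zeta}{(h^2+\zeta^2)^{\frac{n+\alpha}2}} .
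\]
If the first three factors of the integrand are replaced by $1$, we obtain $K(h)$, because $(-\Delta)^s=\Lambda$ on functions of one coordinate. Hence $|\partial_r^j(K_n(r,h)-K(h))|\lesssim|h|^{-\alpha}$ for $j\le2$. This is integrable near $h=0$, and Minkowski's inequality concludes.
\end{proof}

\section{Short time existence}
For $s<1/2$ the local theory is that of a symmetric hyperbolic system.

\begin{proposition}\label{p:local}
Let $u_0:\R^n\to\S^2$ with $u_0-Q\in H^\infty=\bigcap_kH^k$. Then \eqref{eq:main} has a unique maximal solution with $u-Q\in C^\infty([0,T_+),H^\infty)$. It conserves the mass and the energy. On compact subintervals of $[0,T_+)$ it depends continuously on $u_0$ in $H^\infty$. If $T_+<\infty$, then $\int_0^{T_+}\|\nabla u\|_\infty dt=\infty$.
\end{proposition}

\begin{proof}
Lemma \ref{l:skew} and Moser's inequality
\[
\|\nabla^k(fg)-f\nabla^kg\|_2\lesssim\|\nabla f\|_\infty\|\nabla^{k-1}g\|_2+\|\nabla^kf\|_2\|g\|_\infty
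\]
show that $\R^3$-valued solutions $u,\tilde u$ satisfy
\begin{align*}
\tfrac d{dt}\|u-Q\|_{H^k}^2&\lesssim_k\|u\|_{W^{1,\infty}}\|u-Q\|^2_{H^k},\\
\tfrac d{dt}\|u-\tilde u\|_2^2&\lesssim\|u\|_{W^{1,\infty}}\|u-\tilde u\|_2^2 .
\end{align*}
The same holds, uniformly, if the kernel of $(-\Delta)^s$ is cut off near $0$. The truncated equation is an ODE in $Q+H^k$, $k>n/2+1$, and it preserves $|u|$. Existence, uniqueness and the continuation criterion now follow as in \cite[Ch.~2]{Majda}. Continuous dependence follows by interpolating between the two estimates. The mass is conserved because $\int u\wedge(-\Delta)^su\cdot Q=0$, and the energy because $\partial_tu\cdot(-\Delta)^su=0$.
\end{proof}

The continuation criterion can be localized in space.

\begin{lemma}\label{l:interior}
Let $u$ be a solution as in Proposition \ref{p:local} on $[t_0,t_1)$. Let $\Omega\subset\R^n$ be open, let $\Omega_d=\{x:\operatorname{dist}(x,\Omega^c)>d\}$, and put $m(t)=1+\|\nabla u(t)\|_{L^\infty(\Omega)}$. Assume that
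\[
\|u(t_0)-Q\|_{H^s}+\int_{t_0}^{t_1}m\,dt\le C_0 .
\]
Then $u-Q$ and $\partial_tu$ are bounded in $H^k(\Omega_d)$ for all $k$ and $d>0$. The bound depends only on $n,s,k,d,C_0$ and the Sobolev norms of $u(t_0)-Q$ on $\Omega$.
\end{lemma}

\begin{proof}
By a cutoff we mean a smooth function that is bounded with all its derivatives and is supported in some $\Omega_d$. Suppose that every cutoff times $u-Q$ is bounded in $B^\sigma_{2,\infty}$ on $[t_0,t_1)$. For $\sigma=s$ this follows from the conservation laws. We show that it then holds with $\sigma+\eps/2$. Iteration gives the bound for $u-Q$, and the equation gives the bound for $\partial_tu$.

Take cutoffs $\chi_0,\chi_1,\chi_2$, each equal to $1$ on a uniform neighborhood of the support of the previous one. Put
\[
g=\chi_2(u-Q),\qquad a=Q+g,\qquad B=(-\Delta)^sg+\chi_1(-\Delta)^s(u-a).
\]
The last summand of $B$ is bounded in every $H^k$, because the supports of $\chi_1$ and $u-a$ are separated. We have $\partial_tg=-a\wedge B+r$. The error $r$ vanishes where $\chi_1=1$, and it is bounded in $H^{-n-1}$ because $u-Q$ is bounded in $H^s\cap L^\infty$.

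Let $\Delta_j$, $j\ge0$, be the inhomogeneous Littlewood--Paley projections, with kernels $\varphi_j$, and write $g_j=\Delta_jg$, $B_j=\Delta_jB$. Then $\|\chi_0\Delta_jr\|_2$ decays faster than any power of $2^{-j}$. As in \cite[Appendix C]{DS}, for $j\ge1$ we write
\[
\Delta_j(a\wedge B)=a\wedge B_j+g_j\wedge B+C_j(g,B),
\]
\[
C_j(g,B)(x)=\int\varphi_j(h)\big(g(x-h)-g(x)\big)\wedge\big(B(x-h)-B(x)\big)\,dh .
\]
We know that $\|g\|_{W^{1,\infty}}+\|B\|_{C^\eps}\lesssim m$, $\|g_l\|_2\lesssim2^{-l\sigma}$ and $\|B_l\|_2\lesssim2^{l(\alpha-\sigma)}$. Split $g$ into the frequencies below and above $2^{j-5}$. The high part has $L^2$ norm $O(2^{-j\sigma})$, and the difference of $B$ contributes $m2^{-j\eps}$. For the low part only the $B_l$ with $|l-j|\le5$ enter, and the difference of $g$ contributes $m2^{-j}$. Both cases give
\[
\|C_j(g,B)\|_2\lesssim m\,2^{-j(\sigma+\eps)} .
\]
On $g_j$ the operator $(-\Delta)^s$ acts by convolution with an even kernel whose first absolute moment is $O(2^{-j\eps})$. Symmetrizing as in Lemma \ref{l:skew},
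\[
\Big|\int\big(\chi_0^2a\wedge(-\Delta)^sg_j\big)\cdot g_j\Big|\lesssim m\,2^{-j\eps}\|g_j\|_2^2 .
\]
Since $(g_j\wedge B)\cdot g_j=0$, we obtain $\frac d{dt}\|\chi_0g_j\|_2^2\lesssim m\,2^{-j(2\sigma+\eps)}$. We integrate in time and use $\|[\Delta_j,\chi_0]g\|_2\lesssim2^{-j(\sigma+1)}$. This bounds $\chi_0g=\chi_0(u-Q)$ in $B^{\sigma+\eps/2}_{2,\infty}$.
\end{proof}

\end{document}
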